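# Coulomb gas and quantum Hall states on spheres with conical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute, up to $o(1)$, the free energy of the two-dimensional Coulomb gas on a sphere with conical singularities of arbitrary angles and with point charges, for every inverse temperature $0<\beta\le 2$. Each singularity contributes an explicit multiple of $\log N$ and a universal constant. The shape of the surface enters through the spectral determinant of the Friedrichs Laplacian and the Coulomb energy of the charges. In particular, we find the normalization of the integer quantum Hall state on spherical, flat and hyperbolic cone spheres, correcting a formula proposed by Klevtsov.

## 1. Introduction and main results

This paper determines how conical singularities affect the partition function of a Coulomb gas with many particles. The question comes from the quantum Hall effect on singular surfaces, which is the first motivation for Kalvin's evaluation of the determinant on hyperbolic cones [14]. Can, Chiu, Laskin and Wiegmann [7, 9] predicted that a cone point behaves like a primary field of a conformal field theory. Klevtsov [16] solved two rotationally symmetric examples with $\beta=2$ and proposed a general formula involving the spectral determinant. We obtain the asymptotics in genus zero for any number of cones, all angles and all $0<\beta\le2$.

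Our method is cutting and pasting, as in the BFK formula [6] used in [14]. We prove a gluing formula for the gas: the cost of replacing a cone by a smooth cap depends, up to an exponentially small error, only on the cone and the cap. Comparing caps of different sizes then isolates the contribution of the vertex. No exact solvability is needed.

The cone of angle $2\pi a$ and curvature $K$ has the metric
$$
g_{a,K}=\frac{4a^2|\xi|^{2a-2}|d\xi|^2}{(1+K|\xi|^{2a})^2}.
$$
Let $g$ be a conformal metric on the Riemann sphere $\hat{\mathbb C}$, smooth away from finitely many marked points $p_j$. We assume that near $p_j$, in a suitable holomorphic coordinate, $g$ is a constant multiple of some $g_{a_j,K_j}$ with $a_j>0$. The value $a_j=1$ is allowed.

Let $\Delta_g\ge0$ be the Friedrichs Laplacian, $\det\Delta_g$ its zeta-regularized determinant with the zero eigenvalue excluded, and $G$ its Green function with zero mean. The regular parts of $G$ are
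$$
m(x)=\lim_{y\to x}\Big(G(x,y)+\frac{\log\operatorname{dist}(x,y)}{2\pi}\Big),\qquad
m_j=\lim_{y\to p_j}\Big(G(p_j,y)+\frac{\log\operatorname{dist}(p_j,y)}{2\pi a_j}\Big).
$$
Place a charge $q_j\in\mathbb R$ at $p_j$. The partition function of $N$ unit charges in a uniform neutralizing background is
$$
Z_N(g,q)=\frac1{N!}\int\exp\Big(-2\pi\beta\Big[\sum_{i<l}G(x_i,x_l)+\frac12\sum_i m(x_i)+\sum_{i,j}q_jG(x_i,p_j)\Big]\Big)\prod_i dA(x_i).
$$
We assume that it converges at the marked points, that is,
$$
\gamma_j:=\beta q_j+(2-\beta/2)(a_j-1)>-2 .
$$
Finally, put $\Pi(q)=\sum_{j\ne l}q_jq_lG(p_j,p_l)+\sum_jq_j^2m_j$.

**Theorem 1.1.** *Let $0<\beta\le2$. There are constants $e_\beta,c_\beta$ and a function $c_\beta(a,q)$, with $c_\beta(1,0)=0$, such that for all $g$ of unit area and all charges as above*
$$
\begin{aligned}
\log Z_N(g,q)={}&\Big(\frac\beta4-1\Big)N\log N+e_\beta N+\Big(-\frac16+\sum_j\frac{6\beta q_j^2-(a_j-1)^2}{24a_j}\Big)\log N\\
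&+\frac12\log\det\Delta_g+\pi\beta\,\Pi(q)+c_\beta+\sum_jc_\beta(a_j,q_j)+o(1).
\end{aligned}\tag{1.1}
$$

When all $a_j=1$, the ratio $Z_N(g,q)/Z_N(g,0)$ is a joint moment of the characteristic polynomial, so (1.1) contains Fisher–Hartwig asymptotics. For the quantum Hall state one omits the self-energy $m$, and we obtain the following.

**Corollary 1.2.** *Let $g$ have unit area and constant curvature of any sign. Put $\bar m=\int m\,dA$ and $c=1-3\beta/2$. Then*
$$
\begin{aligned}
\log\frac1{N!}\int e^{-2\pi\beta\sum_{i<l}G(x_i,x_l)}\prod_i dA(x_i)={}&\Big(\frac\beta4-1\Big)N\log N+e_\beta N+\pi\beta(N-1)\bar m\\
&-\Big(\frac16+\frac c{24}\sum_j\frac{(a_j-1)^2}{a_j}\Big)\log N+\frac c2\log\det\Delta_g+C+o(1),
\end{aligned}
$$
*where $C$ depends only on $\beta$ and the angles.*

The number $c$ is the central charge predicted in [8, 7]. For $\beta=2$ the integral is, up to an explicit factor, the squared norm of the integer quantum Hall state studied in [16]. The cone contribution to $\log N$ is the one proposed there, but the determinant appears with the power $-1$ instead of $-1/2$. The examples in [16] cannot separate the two, because their shape is fixed by the angle.

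For hyperbolic orbifolds, $\det\Delta_g$ is the derivative at $1$ of the Selberg zeta function, times a constant depending on the signature [22]. Thus $Z_N(g,0)/Z_N(g',0)$, for two such orbifolds of equal signature, tends to the square root of the ratio of these values.

At $\beta=2$ all constants can be expressed through the Barnes double zeta function $\zeta_B(s;a,1,x)=\sum_{k,l\ge0}(ak+l+x)^{-s}$ and the Riemann zeta function $\zeta_R$.

**Corollary 1.3.** *We have $e_2=\frac12\log 2\pi^2$, $c_2=4\zeta_R'(-1)-\frac13+\frac13\log4\pi$, and*
$$
\begin{aligned}
c_2(a,q)={}&\zeta_B'\big(0;a,1,q+\tfrac{a+1}2\big)+\zeta_B'(0;a,1,1)-2\zeta_R'(-1)+\frac{1-a}6-\frac q2+\frac{q^2}{2a}\log\pi a\\
&+\frac1{24}\Big(a+6+\frac1a\Big)\log a-\frac1{24}\Big(a-2+\frac1a\Big)\log4\pi .
\end{aligned}
$$

For smooth metrics the logarithmic term and the determinant were predicted in [13, 25]. For $\beta=2$ they were established in [17, 21, 4], and planar Fisher–Hartwig asymptotics were proved in [24, 3]. For general $\beta$, expansions to order $N$ are given in [1, 20]. Here the smooth case is an intermediate step, and our subject is the singular terms.

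Exponential decay of correlations in the plane for $\beta\le2$ was recently proved by Boursier and Leblé [5], and we claim no priority for that phenomenon. We need a version for singular backgrounds and holomorphic observables, and prove it directly. The proof combines the Helffer–Sjöstrand representation [12] with Agmon weights and the Bochner–Kodaira formula. Complex-analytic positivity was applied to the Coulomb gas earlier in [2, 10, 19]. Lemma 2.2 is Thoma's isotropic averaging [23], and Ward identities are used in the spirit of [25, 8]. We do not treat higher genus or $\beta>2$, so the fractional Laughlin states are not covered.

There are three further sections. Section 2 contains the screening estimate, and Section 3 treats smooth metrics. In Section 4 we establish the gluing formula and prove Theorem 1.1 and both corollaries. The closing Remark 4.4 checks the constants in the simplest singular case.

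## 2. Preliminaries: screening

It is convenient to work at density one. For a metric of area $t=n+\sum q_j$ with $n\in\mathbb N$, set
$$
\mathcal Z(g,q)=e^{-\pi\beta\Pi(q)}Z_n(g,q),\qquad \Lambda(g,q)=\log\mathcal Z(g,q)-\tfrac12\log(\det\Delta_g/t).
$$
We omit $q$ when there are no marked points. Write $g=e^{2\phi}|dz|^2$ with $\infty$ unmarked, $\mu=\sum\delta_{x_i}$ and $Q=\mu+\sum q_j\delta_{p_j}-dA$. Since $Q$ has total mass zero,
$$
\mathcal Z(g,q)=\frac1{n!}\int\exp\Big(\frac\beta2\iint_{z\ne y}\log|z-y|\,dQ\,dQ-\frac\beta2\sum_jq_j^2\ell_j\Big)\prod_ie^{(2-\beta/2)\phi(z_i)}d^2z_i,\tag{2.1}
$$
where $\ell_j=\lim_{z\to p_j}\big(a_j^{-1}\log\operatorname{dist}(z,p_j)-\log|z-p_j|\big)$.

We use the singular Polyakov formula [15, Theorem 1.1]. If $g'$ is smooth and $g=e^{2\varphi}g'$, with areas $A',A$ and Gaussian curvatures $K',K$, then
$$
\log\frac{\det\Delta_g/A}{\det\Delta_{g'}/A'}=-\frac1{12\pi}\int\varphi\,(K\,dA+K'dA')+\sum_j\Big(\frac{a_j-1}{6a_j}\varphi_j-\mathsf C(a_j)\Big).\tag{2.2}
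$$
Here $\varphi_j$ is the limit at $p_j$ of $\varphi-(a_j-1)\log\operatorname{dist}_{g'}(\cdot,p_j)$, and $\mathsf C$ is an explicit function with $\mathsf C(1)=0$. By the same paper, the spectral zeta function satisfies
$$
\zeta(0)+1=\frac13+\frac1{12}\sum_j\frac{(a_j-1)^2}{a_j}.\tag{2.3}
$$

Let $dA_0$, $\Delta_0$ and $\sigma$ be the area form, Laplacian and chordal distance of the unit sphere. A *gas* is a probability measure on $\hat{\mathbb C}^n$ proportional to
$$
\prod_{i<l}\sigma(x_i,x_l)^\beta\prod_ie^{-w(x_i)}dA_0(x_i)=\mathrm{const}\prod_{i<l}|z_i-z_l|^\beta\prod_ie^{-W(z_i)}d^2z_i .
$$
It is determined by $n$ and the measure
$$
M=4\partial\bar\partial W\,d^2z=\big(-\Delta_0w+\tfrac\beta2(n-1)+2\big)dA_0 ,
$$
which is Möbius covariant and has mass $2\pi(\beta(n-1)+4)$. For the gas in (2.1),
$$
M=\big(2\pi\beta+(2-\beta/2)K\big)dA-2\pi\sum_j\gamma_j\delta_{p_j}.\tag{2.4}
$$
All observables are symmetric in the particles, and $\operatorname{Cov}(F,Y)=\mathbb EFY-\mathbb EF\,\mathbb EY$.

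**Lemma 2.1.** *Let $M\ge0$. Let $U,V$ be closed sets at spherical distance at least $d>0$, and suppose that $M\ge\lambda^2dA_0$ on $\{0<\operatorname{dist}(\cdot,U)<d\}$. Let $F\in L^2$ be holomorphic in each $x_i$ outside $V$, and let $Y\in L^2$ depend only on the particles in $U$. Then*
$$
|\operatorname{Cov}(F,Y)|\le2e^{-\lambda d/4}\|F\|_2\|Y\|_2 .
$$

*Proof.* We first regularize. Replace $w$ by $e^{-\varepsilon\Delta_0}w$, which is at least $w-C\varepsilon$. Then $M$ acquires a smooth positive density $M_\varepsilon$. Take a smooth convex function $\chi_1$ with $\chi_1(t)=t$ for $t\ge-1$ that is constant for $t\le-3$, and put $\chi(t)=\chi_1(\delta t)/\delta$. Thus $0\le\chi'\le1$ and $0\le\chi''\le C\delta$. Replace $\sigma^\beta$ by
$$
\sigma^2\exp\big(-(1-\beta/2)\chi(\log\sigma^2)\big)\le\sigma^\beta .
$$
By dominated convergence it suffices to treat small $\varepsilon$ and then sufficiently small $\delta$.

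The regularized density is $|s|^2$, where $s=\prod_{i<l}(z_i-z_l)$ is a section of $L=\mathcal O(n-1)^{\boxtimes n}$ with a smooth Hermitian metric, normalized so that $\|s\|=1$. Every antisymmetric holomorphic section of $L$ is a multiple of $s$.

Use the product round metric, with norms scaled so that $|\bar\partial h|=|\nabla h|$ for real $h$. For an $L$-valued $(0,1)$-form $\eta$, let $\eta_i$ be its component along the $i$-th factor. The Bochner–Kodaira formula [18] gives
$$
\mathcal Q(\eta):=\|\bar\partial\eta\|^2+\|\bar\partial^*\eta\|^2=\|\nabla^{0,1}\eta\|^2+\sum_i\int M_i|\eta_i|^2+\Big(1-\frac\beta2\Big)\sum_{i<l}\int\chi''|\alpha_{il}+\alpha_{li}|^2 .
$$
Here $\alpha_{il}$ is the contraction of $\eta_i$ with the $x_i$-gradient of $\log\sigma(x_i,x_l)^2$, so $|\alpha_{il}|\le C|\eta_i|/\sigma$. The diagonal coefficient is
$$
M_i=-\Delta_0w(x_i)+n+1-(1-\beta/2)\sum_{l\ne i}\chi'\big(\log\sigma(x_i,x_l)^2\big)\ \ge\ M_\varepsilon(x_i).
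$$
This is where $\beta\le2$ is used.

The projection of $Fs$ onto the holomorphic sections is antisymmetric, so it equals $(\mathbb EF)s$. Hodge theory therefore gives $\omega\in H^1$ with $\bar\partial\omega=0$ and $\bar\partial^*\omega=(F-\mathbb EF)s$. Hence $\mathcal Q(\omega,\eta)=\langle Fs,\bar\partial^*\eta\rangle$ for all $\eta\in H^1$.

Choose a smooth $h$ on the sphere that vanishes near $V$, equals a constant $h_0\ge\lambda d/4$ near $U$, and satisfies $|\nabla h|\le\lambda/3$, with $\nabla h$ supported in $\{0<\operatorname{dist}(\cdot,U)<d\}$. For small $\varepsilon$ we have $|\nabla h|^2\le M_\varepsilon/4$. Let $\omega^h$ have components $e^{h(x_i)}\omega_i$, and compare $\operatorname{Re}\mathcal Q(\omega,\omega^{2h})$ with $\mathcal Q(\omega^h)$.

The splitting into components is parallel, so the gradient term loses exactly $\sum_i\||\nabla h(x_i)|\,\omega_i^h\|^2$. The diagonal term is unchanged. The last term changes by multiples of
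$$
\chi''\big(\cosh(h(x_i)-h(x_l))-1\big)\operatorname{Re}\alpha_{il}\bar\alpha_{li},
$$
with the $\alpha$'s formed from $\omega^h$. The bracket is $O(\sigma^2)$, so this change is $O(\delta)\|\omega^h\|^2$. For small $\delta$ we get
$$
\operatorname{Re}\mathcal Q(\omega,\omega^{2h})\ge\tfrac12\mathcal Q(\omega^h).
$$

The $i$-th component of $\omega^{2h}-\omega$ vanishes when $x_i$ is near $V$, and $F$ is holomorphic in $x_i$ off $V$. Thus $\mathcal Q(\omega,\omega^{2h})=\mathcal Q(\omega)\le\|F\|_2^2$. Similarly, $\bar Y$ is constant in $x_i$ off $U$, so
$$
\operatorname{Cov}(F,Y)=\langle\bar\partial^*\omega,\bar Ys\rangle=e^{-h_0}\langle\bar\partial^*\omega^h,\bar Ys\rangle .
$$
The Cauchy–Schwarz inequality completes the proof. ∎

**Lemma 2.2.** *Suppose that on $|z|<6r$ the function $W$ is the sum of a harmonic function and a function $W_0$ with $|W_0|\le C$. Then, with $C'$ depending only on $C$, $\beta$ and the exponent $\gamma$ in (iii):*

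*(i) The probability of at least $k$ particles in $|z|<r$ is at most $n^k2^{-\beta k(k-1)/2}e^{C'k}$.*

*(ii) The conditional density of one particle given the others is at most $C'r^{-2}$ on $|z|<r$. If $W_0$ is $C/r$-Lipschitz, this density has modulus of continuity $C'r^{-2}(|z-z'|/r)^{\min(\beta,1)}$ there.*

*(iii) If $\Xi=\prod_i\Xi_0(z_i)$ with $\Xi_0\ge\min(1,|z|/r)^\gamma$ and $\gamma\ge0$, then $\mathbb E\,\Xi\ge e^{-C'\log^3n}$ for large $n$.*

*Proof.* Given the other particles, the density of $z_1,\dots,z_k$ on the large disk is
$$
p=\prod_{i<l}|z_i-z_l|^\beta\prod_i|f(z_i)|^\beta e^{-W_0(z_i)},
$$
with $f$ holomorphic. For $|z_i|<r$, average $\log p$ over the independent shifts $z_i+4re^{\mathrm i\theta_i}$. The average of $\log|f|$ does not decrease. The average of each $\log|z_i-z_l|$ is at least $\log4r\ge\log|z_i-z_l|+\log2$. By Jensen's inequality, $p$ is at most $2^{-\beta k(k-1)/2}e^{C'k}$ times the average of its shifts. Integration and a union bound give (i).

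For $k=1$, the sub-mean value inequality gives $|f|^\beta\le C'r^{-2}$ on $|z|<2r$. Together with Cauchy's estimate this proves (ii).

By (i) and (ii), with probability at least $1/2$ there are at most $\log^2n$ particles in $|z|<r$ and none in $|z|<r/n$. This gives (iii). ∎

## 3. Smooth metrics

In this section $g$ is smooth and has unit area, and we study the gas of $Ng$. The estimates are uniform when the conformal factor of $g$ relative to the round metric stays in a bounded subset of $C^\infty$. Put $R=N^{-1/2}\log^2N$, and write $A\prec B$ for $|A|\le C(\log N)^CB$. By Lemma 2.2(i), each moment of the number of particles in a disk of radius $CR$ is $\prec1$.

Let $\rho=\mathbb E\mu$, $\bar Q=\rho-N\,dA$ and $S=\mathbb E(\mu\otimes\mu)-\rho\otimes\rho$. A kernel depending on only one variable has zero $S$-integral. Also,
$$
\iint f\,dS=O(N^{-\infty})\|f\|_{C^5}\quad\text{if } f(x,y)=0 \text{ for }\operatorname{dist}(x,y)<R/2 .\tag{3.1}
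$$
To see this, localize $f$ to products of disks of radius $R/10$, expand in a Fourier series, and apply Lemma 2.1 with $\lambda\asymp\sqrt N$.

For a compactly supported smooth function $v$, let $k_v(z,y)=(v(z)-v(y))/(z-y)$ and $k_v(z,z)=\partial v(z)$. Integration by parts gives the Ward identity
$$
\mathbb E\sum_iv(z_i)\partial_iY=-\mathbb E[A_vY],\qquad A_v=\frac\beta2\sum_{i<l}k_v(z_i,z_l)+\sum_i(\partial v-v\,\partial W)(z_i).\tag{3.2}
$$
In particular $\mathbb EA_v=0$.

Around any point $x$, choose a holomorphic coordinate $\xi$ in which
$$
g=(1+\kappa|\xi|^2)^{-2}\big(1+O(|\xi|^3)\big)|d\xi|^2,\qquad\kappa=K(x)/4 .
$$
By (2.4), on $|\xi|<10R$ we have
$$
M=4B(1+\kappa|\xi|^2)^{-2}(1+\epsilon)\,d^2\xi,\qquad B=\tfrac{\pi\beta}2N+O(1),\quad\epsilon\prec N^{-3/2}.\tag{3.3}
$$

**Lemma 3.1.** *Let $Y$ be Lipschitz and depend only on the particles in $|\xi|\le7R$.*

*(i) Let $v$ be holomorphic on $|\xi|<9R$, let $u$ be a function on the sphere with $4\bar\partial u\,d^2\xi=vM$ on that disk, and let $|u|,|v|\le N^C$. Then*
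$$
\mathbb E\sum_iv(\xi_i)\partial_{\xi_i}Y=\operatorname{Cov}\Big(\sum_iu(x_i),Y\Big)+O(N^{-\infty})\|Y\|_2 .
$$

*(ii) Let $v=\alpha+\mathrm i\tau\xi+\kappa\bar\alpha\xi^2$ with $|\alpha|\le R$ and $\tau\in[-1,1]$. Let $X=v\partial_\xi+\bar v\partial_{\bar\xi}$ act on all particles. Then $\mathbb E[XY]\prec N^{-3/2}\|Y\|_2$.*

*Proof.* Cut off the vector field $v\partial_\xi$ outside $|\xi|\le8R$ and express it in a stereographic coordinate. The observable $A_v+\sum u(x_i)$ is holomorphic in each particle on $|\xi|<8R$. Now (3.2) and Lemma 2.1 give (i).

For (ii), the function
$$
u_0=B\,\frac{\alpha\bar\xi-\bar\alpha\xi+\mathrm i\tau|\xi|^2}{1+\kappa|\xi|^2}
$$
is purely imaginary and satisfies $\bar\partial u_0=Bv(1+\kappa|\xi|^2)^{-2}$. By (3.3), adding a Cauchy transform $u_1\prec N^{-3/2}$ and extending by zero gives a function $u$ as in (i). For real $Y$, take twice the real part of (i). Only $\operatorname{Re}u_1$ remains, and the moment bound finishes the proof. ∎

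The fields $X$ in (ii) are the Killing fields of the model metric $(1+\kappa|\xi|^2)^{-2}|d\xi|^2$. Denote by $X_1,X_2,X_3$ those with $(\alpha,\tau)=(R,0),(\mathrm iR,0),(0,1)$.

**Lemma 3.2.** *The density of $\bar Q$ has $BV$ norm $\prec1$. For $v$ supported in a fixed disk,*
$$
\iint k_v\,dS+\frac1{6\pi\beta}\int v\,\partial K\,dA\prec N^{-1/2}\|v\|_{C^5}.
$$

*Proof.* Lemma 3.1(ii) with $Y=\sum f(x_i)$ gives
$$
\int X_af\,d\rho\prec N^{-3/2}\sup|f|\tag{3.4}
$$
for $f$ supported in $|\xi|<7R$. The $g$-divergence of $X_a$ is $O(R^3)$, and $X_1,X_2$ form a frame of size $R$. So the density of $\rho$ has variation $\prec N^{-1}$ on this disk. Summing over $O(N)$ disks and using $\int d\bar Q=0$ proves the first claim.

For the second, let $\|v\|_{C^5}\le1$. We may replace $k_v(z,y)$ by $k_v(z,y)-k_v(z,z)$. Insert a partition of unity in the first variable, with $O(N)$ functions $\theta$, each supported in a disk $|\xi|<R$ around a point $x$. Let $\xi,\eta$ be the coordinates of the two variables, and put $\zeta=(\eta-\xi)/(1+\kappa\bar\xi\eta)$. By (3.1) we may insert a cutoff $\chi(|\zeta|/R)$, equal to $1$ for $|\zeta|\le R$ and to $0$ for $|\zeta|\ge2R$. Taylor's formula gives
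$$
k_v(z,y)-k_v(z,z)=\sum c_{jl}(\xi)\,\zeta^j\bar\zeta^l+O(|\zeta|^3).
$$
The sum is over $j\ge-1$, $l\ge0$, $0\le j+l\le2$, $(j,l)\ne(0,0)$, and every term is set to zero on the diagonal. The remainder contributes $\prec N^{-3/2}$ for each $\theta$.

*Terms with $j\ne l$.* The model rotation about the point $\xi$ is the Killing field with
$$
\alpha=\frac{-\mathrm i\xi}{1+\kappa|\xi|^2},\qquad\tau=\frac{1-\kappa|\xi|^2}{1+\kappa|\xi|^2}.
$$
It equals $\sum_ay_a(\xi)X_a$ with bounded real coefficients $y_a$. Let $X_a$ act on both variables. For $f=c(\xi)\chi\,\zeta^j\bar\zeta^l$ we then have
$$
\sum_aX_a(y_af)=\Big(\mathrm i(j-l)+\sum_aX_ay_a\Big)f .
$$
The bracket has modulus at least $1$, since its second term is real. Hence our term has the form $\sum_aX_af_a$ with bounded $f_a$.

Cut off a small neighborhood of the diagonal by a function of $|\zeta|$, which is annihilated by the $X_a$. Apply Lemma 3.1(ii) to $\sum_{i\ne i'}f_a(x_i,x_{i'})$, and apply (3.4) in each variable of $\rho\otimes\rho$. The resulting bound $\prec N^{-3/2}$ does not depend on the cutoff, which can therefore be removed.

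*The term $j=l=1$.* With an error $\prec N^{-3/2}$, replace $c_{11}(\xi)|\zeta|^2$ by $c_{11}(0)|\eta-\xi|^2$. By (3.1), replace $\chi$ by a cutoff in $\eta$ equal to $1$ on $|\eta|\le9R$. In
$$
|\eta-\xi|^2=|\eta|^2-\xi\bar\eta-\bar\xi\eta+|\xi|^2
$$
the last two terms are holomorphic in $\eta$, so they contribute $O(N^{-\infty})$. For the first two, use Lemma 3.1(i) with the fields $\eta\partial_\eta$ and $\partial_\eta$. The corresponding functions $u$ are $B|\eta|^2$ and $B\bar\eta$, up to Cauchy transforms of sizes $\prec N^{-1}$ and $\prec N^{-1/2}$. Up to an error $\prec N^{-2}$, the $S$-integral of $\theta|\eta-\xi|^2$ is thus
$$
B^{-1}\int\big(\xi\,\partial\theta-\partial(\xi\theta)\big)d\rho=-B^{-1}\int\theta\,d\rho .
$$

Write $c(x)=c_{11}(0)$. Summing over $\theta$ and using the first claim, we obtain
$$
\iint k_v\,dS+\frac2{\pi\beta}\int c\,dA\prec N^{-1/2}.
$$

It remains to compute $c(x)$, the coefficient of $\eta\bar\eta$ in $k_v(x,y)$. The normalization of $\xi$ gives $|\xi'(x)|^2=e^{2\phi(x)}$, and its Schwarzian at $x$ is $\mathcal S=2(\partial^2\phi-(\partial\phi)^2)$. The coefficient of $\eta$ in $1/(y-x)$ is $\mathcal S/(6\xi'(x))$. Since $\partial_{\bar y}k_v=\bar\partial v(y)/(y-x)$, we find
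$$
c=e^{-2\phi}\Big(\tfrac12\partial^2\bar\partial v+\tfrac13\big(\partial^2\phi-(\partial\phi)^2\big)\bar\partial v\Big).
$$
Now $\bar\partial(\partial^2\phi-(\partial\phi)^2)=-\frac14e^{2\phi}\partial K$. Integration by parts gives $\int c\,dA=\frac1{12}\int v\,\partial K\,dA$. ∎

**Lemma 3.3.** *Let $\Lambda_N$ be the value of $\Lambda$ on the round sphere of area $N$. Then $\Lambda(Ng)=\Lambda_N+O(N^{-1/4})$.*

*Proof.* Let $f$ be supported in a chart, and put $v=e^{-2\phi}\bar\partial f$. Insert $\mu=Q+N\,dA$ in (3.2), and use $\int\bar\partial f(y)(y-z)^{-1}d^2y=-\pi f(z)$. The identity $\mathbb EA_v=0$ becomes
$$
\frac{\pi\beta N}2\int f\,d\bar Q+\frac{4-\beta}{16}\int\Delta_gf\,d\bar Q=\frac\beta4\iint k_v\,(dS+d\bar Q\,d\bar Q).\tag{3.5}
$$
By Lemma 3.2 and a partition of unity, $\int f\,d\bar Q\prec N^{-1}\|f\|_{C^6}$ for every smooth $f$. Mollifying a bounded function at scale $s$ and using the $BV$ bound, we see that the total variation of the measure $\bar Q$ is $\prec s+N^{-1}s^{-6}$. Take $s=N^{-1/7}$. Then the term $d\bar Q\,d\bar Q$ in (3.5) is $O(N^{-1/4})$. So for every smooth $f$ the left side of (3.5) equals
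$$
-\frac1{96\pi}\int K\,\Delta_gf\,dA+O(N^{-1/4})\|f\|_{C^6}.
$$

Join $g$ linearly to the round metric of unit area. Along this path let $\psi=\dot\phi$, and let $f$ be the derivative of $\int\log|z-y|\,dA(y)$. Then $\Delta_gf=-4\pi\psi$. By (2.1), the derivative of $\log\mathcal Z$ is
$$
-\beta N\int f\,d\bar Q+\Big(2-\frac\beta2\Big)\int\psi\,d\bar Q=-\frac1{12\pi}\int K\psi\,dA+O(N^{-1/4}),
$$
because the left side is $-2/\pi$ times that of (3.5). By (2.2), the main term is half the derivative of $\log\det\Delta_g$. ∎

## 4. From smooth to conical metrics

We first show that the gas inside a disk does not feel the rest of the surface. The gluing formula and the dependence on $N$ follow from this.

Let $N$ be a large parameter, and call a quantity *negligible* if it is $O(e^{-c\sqrt N})$. A gas is *admissible* if $n\le CN$, $M\ge0$, and $\int e^{-(1+1/C)w}dA_0\le e^{CN}$, where $w$ is normalized to have zero mean. For fixed $n$ this class is convex in $M$, by Hölder's inequality.

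An observable is *tame* if it is bounded by $N^C(1+\sum|h(x_i)|)$ for some $h$ with $\int e^{|h|/C}dA_0\le e^{CN}$. For example, $h$ may be the function $w$ of an admissible gas, since $w\le CN$. A tame observable has $L^2$ norm $N^{O(1)}$ in any admissible gas. Indeed, Hölder's inequality for the numerator and Jensen's inequality for the normalizing constant give $\mathbb Ee^{\varepsilon\sum|h(x_i)|}\le e^{CN^2}$ for a small fixed $\varepsilon$.

Write $D_r=\{|\xi|<r\}$. A *patch* is an injective holomorphic map $\Phi:D_3\to\hat{\mathbb C}$, taken from a fixed compact family, such that $\Phi^*M\ge cN\,d^2\xi$ on $D_2\setminus D_1$ and $M$ has mass at least $cN$ outside $\Phi(D_2)$.

**Lemma 4.1.** *Let two admissible gases $(n,M)$ and $(n',M')$ have patches with $\Phi^*M=\Phi'^*M'$ on $D_2$. If a tame observable $Y$ depends only on the particles in $D_1$, then its two expectations differ by a negligible amount.*

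*Proof.* We may assume that $Y$ is real. We connect the gases by three kinds of moves.

*(a) Changing $M$ outside the patch.* Let $n=n'$ and $\Phi=\Phi'$, and interpolate linearly. The derivative of $\mathbb EY$ is $-\operatorname{Cov}(\sum(w'-w)(x_i),Y)$. The function $w'-w$ is harmonic on $\Phi(D_2)$ and has $L^1$ norm $O(N)$. On $\Phi(D_{3/2})$ it is therefore the real part of a holomorphic function of size $O(N)$. So the sum is the real part of a tame observable that is holomorphic on $\Phi(D_{3/2})$, and Lemma 2.1 applies.

*(b) Changing the embedding.* After a Möbius transformation, $\Phi(D_3)\subset\mathbb C$ and $\Phi(\xi)=\xi+O(\xi^2)$. The maps $\Phi_s(\xi)=\Phi(s\xi)/s$, $0\le s\le1$, join the identity to $\Phi$. Extend $\partial_s\Phi_s\circ\Phi_s^{-1}$ from $\Phi_s(D_{5/2})$ to a compactly supported smooth field $v$, and transport $M$ by its flow. The resulting gases $(n,M_s)$ are admissible.

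Pull them back by the flow. Up to a constant, the $s$-derivative of the logarithm of the density is the real part of
$$
\beta\sum_{i<l}k_v(z_i,z_l)+\sum_i\Big(2\partial v(z_i)-\frac1{2\pi}\int k_v(z_i,y)\,dM_s(y)\Big).
$$
This is $O(N^2)$ and holomorphic in each particle on $\Phi_s(D_2)$. Lemma 2.1 applies again, so we may take $\Phi=\Phi'=\mathrm{id}$.

*(c) Removing one particle.* It suffices to compare $k+1$ and $k$ particles, for each $k$ between $n$ and $n'$. By (a), we are free to choose the measure outside $D_2$. For $k+1$ particles, call it $M''$. Let it coincide with the measure of the rotation-invariant gas ($w=0$) on a small fixed disk around a point $p\notin\overline D_3$. On the rest of the complement of $D_2$, take a constant multiple of $dA_0$.

Let $\rho_Y$ be the density of the measure $A\mapsto\mathbb E[Y\mu(A)]$. By Lemma 2.2(ii), $\rho_Y(p)$ differs negligibly from the average of $\rho_Y$ over a disk of radius $e^{-c'\sqrt N}$. For small $c'$, Lemma 2.1 then gives $\rho_Y(p)=\rho_1(p)\,\mathbb EY$ up to a negligible error. The same averaging, with (a) applied to a patch around $p$, shows that $\rho_1(p)$ differs negligibly from its value $(k+1)/4\pi$ in the invariant gas. Thus conditioning on a particle at $p$ changes $\mathbb EY$ negligibly.

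Let $\nu$ be the uniform probability measure on $|z-p|<LN^{-1/2}$. For a large constant $L$, the gas $(k,M''-2\pi\beta\nu)$ is admissible. The conditioned law of the other $k$ particles has density $\Xi/\mathbb E\Xi$ with respect to this gas, where
$$
\Xi=\prod_i\exp\Big(\beta\log|z_i-p|-\beta\int\log|z_i-y|\,d\nu(y)\Big)\le1 .
$$
The observable $\Xi$ depends only on the particles in the support of $\nu$, and $\mathbb E\Xi\ge e^{-C\log^3N}$ by Lemma 2.2(iii). Hence $\mathbb E[\Xi Y]/\mathbb E\Xi-\mathbb EY$ is negligible by Lemma 2.1. ∎

The averaging in step (c) shows that Lemma 4.1 also applies to the one-particle density at a point of $D_1$ near which $M\le CN\,dA_0$.

Now consider data $(g,q)$ of area $n+\sum q_j$, with $n\asymp N$. Suppose that the marked points are the centers of disjoint patches $\Phi_j$, and that each $\Phi_j^*g$ is rotation invariant on $D_2$. A *smoothing* is a smooth metric $g^s$ with the following properties: it equals $g$ outside the disks $\Phi_j(D_{1/2})$; each $\Phi_j^*g^s$ is rotation invariant on $D_2$; and its area in the $j$-th disk is that of $g$ minus $q_j$. Its total area is therefore $n$.

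We assume that the conformal factors of $g^s/N$, and of $g/N$ away from the marked points, are bounded in $C^\infty$. Near $p_j$ we assume $g/N=\tau g_{a_j,K}$ with $\tau$, $1/\tau$ and $K$ bounded.

**Lemma 4.2 (gluing formula).** *Up to a negligible error,*
$$
\Lambda(g,q)-\Lambda(g^s)=\sum_jJ_j ,
$$
*where $J_j$ depends only on $q_j$ and on the restrictions of $\Phi_j^*g$ and $\Phi_j^*g^s$ to $D_2$.*

*Proof.* The determinant part has this form by (2.2).

In the $j$-th disk, the measure $\varsigma_j=q_j\delta_0-dA+dA^s$ is rotation invariant and has mass zero. The function
$$
\log\Big|\frac{\Phi_j(\xi)-\Phi_j(\eta)}{\xi-\eta}\Big|
$$
is harmonic in each variable. By the mean value property, the logarithmic potential of $\varsigma_j$ in the coordinate $z$ vanishes outside $\Phi_j(D_{1/2})$. Inside, it equals $h_j(\xi)=\int\log|\xi-\eta|\,d\varsigma_j(\eta)$.

For the same reason,
$$
\iint_{z\ne y}\log|z-y|\,d\varsigma_j\,d\varsigma_j-q_j^2\ell_j
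$$
is unchanged when computed in the coordinate $\xi$: the two corrections $q_j^2\log|\Phi_j'(0)|$ cancel. Thus (2.1) gives
$$
\frac{\mathcal Z(g,q)}{\mathcal Z(g^s)}=\Big(\prod_jC_j\Big)\,\mathbb E^s\exp\Big(-\sum_{i,j}H_j(x_i)\Big).
$$
Here $\mathbb E^s$ refers to the gas of $g^s$. The constant $C_j$ and the function $H_j=-\beta h_j-(2-\beta/2)(\phi-\phi^s)$, supported in the $j$-th disk, depend only on the local data.

If $\gamma_j>0$, the atom in (2.4) is negative, and we spread it out. Let $\nu_j$ be the normalized $g$-area on the disk around $p_j$ of area $L$, a large constant. With $\gamma_j^+=\max(\gamma_j,0)$, write
$$
H_j=H_j^{\rm reg}+H_j^{\rm sing},\qquad H_j^{\rm sing}=\gamma_j^+\Big(\int\log|\xi-\eta|\,d\nu_j(\eta)-\log|\xi|\Big)\ge0 .
$$
Let $\mathbb E_s$, $0\le s\le1$, refer to the gas of $g^s$ tilted by $\exp(-s\sum_{i,j}H_j^{\rm reg}(x_i))$. By (2.4) and $\gamma_j>-2$, these gases are admissible. Put $\Xi_j=\exp(-\sum_iH_j^{\rm sing}(x_i))$. The logarithm of the expectation above is
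$$
-\sum_j\int_0^1\mathbb E_s\sum_iH_j^{\rm reg}(x_i)\,ds+\log\mathbb E_1\prod_j\Xi_j .
$$

By Lemma 2.1, the last expectation differs negligibly from $\prod_j\mathbb E_1\Xi_j$. When $\gamma_j>0$, Lemma 2.2(iii) applies with $r\asymp N^{-1/(2a_j)}$, because $M\le CN|\xi|^{2a_j-2}d^2\xi$ near $p_j$. It gives $\mathbb E_1\Xi_j\ge e^{-C\log^3N}$, so we may take logarithms. Every remaining expectation is that of a tame observable in one disk, and Lemma 4.1 shows that it depends only on the local data. ∎

Let $g_*$ be the round metric of unit area. Fix smooth functions $\theta_1,\theta_2\ge0$ with integral $1$ with respect to $g_*$. Let $\theta_1$ be radial and supported in an annulus in $D_{1/2}$, and let $\theta_2$ be supported outside $D_3$.

**Lemma 4.3.** *There are constants $e_\beta,c_\beta$ such that $\Lambda_N=e_\beta N+c_\beta+O(N^{-1/4})$.*

*Proof.* For integers $0\le k,l\le2N$, put $g^{k,l}=(N+k\theta_1+l\theta_2)g_*$. Consider $g^{k+1,l}$ with a unit charge at $0$. By (2.1), its partition function is $\mathcal Z(g^{k+1,l})$ times the one-particle density at $0$ of the gas of $g^{k+1,l}$, taken with respect to its area form.

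Near $0$ this metric is the round sphere of area $N$, where the density is exactly $1$. By Lemma 4.1, our density differs negligibly from $1$. Moreover, $g^{k,l}$ is a smoothing of the charged surface. By Lemma 4.2, the difference $\Lambda(g^{k+1,l})-\Lambda(g^{k,l})$ is independent of $l$ up to a negligible error. Summing over $k$ and using Lemma 3.3, we get
$$
\Lambda_{N+k+l}-\Lambda_{N+l}=\Lambda_{N+k}-\Lambda_N+O(N^{-1/4}),\qquad0\le k,l\le2N .
$$

Summation over dyadic ranges shows that $\Lambda_{N+k}-\Lambda_N$ has a limit $d(k)$ as $N\to\infty$. The error is $O(N^{-1/4})$, uniformly for $k\le2N$. The function $d$ is additive, so $d(k)=e_\beta k$. A second dyadic summation shows that $\Lambda_N-e_\beta N$ converges at the stated rate. ∎

We can now prove the results of Section 1.

*Proof of Theorem 1.1.* Fix $(a,q)$ and let $|K|\le\frac12\,3^{-2a}$. Choose smooth rotation-invariant metrics $\tilde g_{a,K}$ on $D_2$, depending smoothly on $K$, that equal $g_{a,K}$ outside $D_{1/2}$ and have the same area. For large $T$, the metric $T\tilde g_{a,K}-q\theta_1g_*$ is a smoothing of the cone $Tg_{a,K}$ with charge $q$.

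Extend $g_{a,K}$ from $D_2$ to the sphere, smoothly in $K$ and with total area independent of $K$. Multiply it by $T$, and add a bounded multiple of $\theta_2g_*$ to make the number of particles an integer. Let $J(T,K)$ be $\Lambda$ of this charged surface minus $\Lambda$ of its smoothing. For fixed $T$ it is continuous in $K$, by dominated convergence and (2.2). By Lemma 4.2, $J(T,K)$ is the contribution of this cone and cap on any surface of area comparable to $T$.

For $\frac12\le s\le1$, the substitution $\xi\mapsto s^{1/(2a)}\xi$ turns $Tg_{a,K}$ into $sTg_{a,sK}$. Our surface thus has a second smoothing, made in a smaller disk, whose contribution is $J(sT,sK)$ up to a negligible error. The two smoothed surfaces have the same area, so Lemma 3.3 gives
$$
J(T,K)=J(sT,sK)+O(T^{-1/4}).
$$
Iterating, for all large $T_0$ and all $T\ge T_0$ we obtain
$$
J(T,K)=J(T_0,KT_0/T)+O(T_0^{-1/4}).
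$$
Let $T\to\infty$, using continuity at $K=0$, and then let $T_0\to\infty$. It follows that $J(T,K)$ has a limit $J_\infty(a,q)$ that does not depend on $K$. Lemma 3.3 gives $J_\infty(1,0)=0$.

Now let $g$ have unit area, and put $t=N+\sum q_j$. After rescaling the local coordinates, $g=\tau_jg_{a_j,K_j}$ on disjoint patches, with $K_j$ in the range above. Smooth all the singularities of $(tg,q)$ as just described. Lemmas 4.2, 3.3 and 4.3 give
$$
\Lambda(tg,q)=e_\beta N+c_\beta+\sum_jJ_\infty(a_j,q_j)+o(1).
$$

Under $g\mapsto tg$ the Green function is unchanged. The function $m$ increases by $(\log t)/4\pi$, the number $m_j$ increases by $(\log t)/4\pi a_j$, and $\log\det\Delta_g$ decreases by $\zeta(0)\log t$. Hence
$$
\begin{aligned}
\log Z_N(g,q)={}&\Lambda(tg,q)+\tfrac12\log\det\Delta_g+\pi\beta\,\Pi(q)\\
&+\Big(\Big(\frac\beta4-1\Big)N+\sum_j\frac{\beta q_j^2}{4a_j}-\frac{\zeta(0)+1}2\Big)\log t .
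\end{aligned}
$$
Insert (2.3) and $N\log t=N\log N+\sum q_j+o(1)$. This yields (1.1) with $c_\beta(a,q)=J_\infty(a,q)+(\beta/4-1)q$. ∎

*Proof of Corollary 1.2.* Put $b_j=a_j-1$ and $|b|=\sum b_j$. By Gauss–Bonnet, the curvature is $K=2\pi(2+|b|)$. Write $g=e^{2\varphi}g_*$. Let $G_*$ be the Green function of $g_*$ and $m_*$ its constant regular part. Put
$$
u=\int G_*(\cdot,y)\,dA(y),\qquad E=\int u\,dA,\qquad\bar\varphi=\int\varphi\,dA,\qquad\bar\varphi_*=\int\varphi\,dA_* .
$$
Then
$$
\begin{gathered}
G(x,y)=G_*(x,y)-u(x)-u(y)+E,\qquad\varphi=\bar\varphi_*+Ku-2\pi\sum_jb_jG_*(\cdot,p_j),\\
m=m_*+\frac\varphi{2\pi}-2u+E,\qquad m_j=m_*+\frac{\varphi_j-\log a_j}{2\pi a_j}-2u(p_j)+E .
\end{gathered}
$$
These formulas give $m=\bar m-\sum b_jG(\cdot,p_j)$. So the normalized integral in the corollary equals $e^{\pi\beta N\bar m}Z_N(g,b/2)$, and $\gamma_j=2b_j>-2$.

Write $\equiv$ for equality up to a constant depending only on the angles. Evaluate the formula for $\varphi$ at the points $p_j$, and also integrate it against $dA$. Using the results to eliminate $G_*(p_j,p_l)$ and $u(p_j)$, we find
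$$
\Pi(b)\equiv\frac{\bar\varphi_*}\pi-\frac{2-|b|}{2\pi}\,\bar\varphi+4E-\frac1{2\pi}\sum_j\frac{b_j\varphi_j}{a_j}.
$$
On the other hand, (2.2) gives
$$
\log\det\Delta_g\equiv-\frac{\bar\varphi_*}3-\frac{2+|b|}6\,\bar\varphi+\frac16\sum_j\frac{b_j\varphi_j}{a_j}.
$$
Since $\bar m=m_*+\bar\varphi/2\pi-E$, we get $\Pi(b)\equiv-\frac3\pi\log\det\Delta_g-4\bar m$. Substitution in (1.1) proves the claim. ∎

*Proof of Corollary 1.3.* The constants are universal, so we may compute them on the spindle $g=(4\pi a)^{-1}g_{a,1}$ with the charge $q$ at both vertices. Here
$$
-2\pi G(z,y)=\log|z-y|-\frac1{2a}\log\big[(1+|z|^{2a})(1+|y|^{2a})\big]+\frac1{2a},
$$
so that $2\pi\Pi=-\frac{q^2}a(2+\log\pi a)$. By [14, Lemma 2.1] with curvature $4\pi a$,
$$
-\log\det\Delta_g=4\zeta_B'(0;a,1,1)-\frac a2+\frac16\Big(a+\frac1a\Big)\log\frac a{4\pi}+\log4\pi a .
$$

Put $t=N+2q$ and $x=q+\frac{a+1}2$. For $\beta=2$ the monomials are orthogonal, and their norms are beta integrals. This gives
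$$
Z_N=e^{N(N+4q)/2a}\Big(\frac\pi a\Big)^{N/2}\,\Gamma\Big(\frac ta+1\Big)^{-N}\prod_{l=0}^{N-1}\Gamma\Big(\frac{l+x}a\Big)^2 .
$$
By Lerch's formula for the Hurwitz zeta function,
$$
\sum_{l<N}\log\Gamma\Big(\frac{l+x}a\Big)=\zeta_B'(0;a,1,x)-\zeta_B'(0;a,1,x+N)+\frac N2\log2\pi-\frac{Nt}{2a}\log a .
$$
The function $\Gamma(s)\zeta_B(s;a,1,y+\frac{a+1}2)$ is the Mellin transform of $e^{-yr}/(4\sinh\frac{ar}2\sinh\frac r2)$. Expanding at $r=0$, we get, as $y\to\infty$,
$$
\zeta_B'\Big(0;a,1,y+\frac{a+1}2\Big)=\frac{y^2}a\Big(\frac34-\frac12\log y\Big)+\frac1{24}\Big(a+\frac1a\Big)\log y+o(1).
$$
With $y=N+q$ and Stirling's formula we arrive at
$$
\log Z_N=\frac N2\log\frac{2\pi^2}N+\Big(\frac{q^2}a-\frac{a+a^{-1}}{12}\Big)\log N+2\zeta_B'(0;a,1,x)-\frac a{12}-q-\frac{2q^2}a+o(1).
$$
Comparison with (1.1) determines $e_2$ and $c_2+2c_2(a,q)$. The case $a=1$, $q=0$ determines $c_2$. ∎

**Remark 4.4.** The simplest singularity, a unit charge on the round sphere, can be checked directly for every $\beta$. By rotation invariance,
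$$
Z_N(g_*,1)=(N+1)\,e^{\pi\beta m_*}Z_{N+1}(g_*,0).
$$
Apply (1.1) to both sides. Relative to $\log Z_N(g_*,0)$, each side gains the same logarithmic term $\frac\beta4\log N$, and the constant terms give
$$
c_\beta(1,1)=e_\beta-1+\frac\beta4 .
$$
For $\beta=2$ this is $\frac12\log2\pi^2-\frac12$. Corollary 1.3 gives the same value, because $\zeta_B(s;1,1,2)=\zeta_R(s-1)-\zeta_R(s)$.

## References

1. R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, Adv. Theor. Math. Phys. 23 (2019).
2. R. Berman, Sharp deviation inequalities for the 2D Coulomb gas and Quantum Hall states, I, arXiv:1906.08529.
3. P. Bourgade, G. Dubach, L. Hartung, A. Keles, Fisher–Hartwig asymptotics for non-Hermitian normal matrices, preprint (2025).
4. L. Bourgoin, Free energy of the Coulomb gas in the determinantal case on Riemann surfaces, arXiv:2508.20598.
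5. J. Boursier, T. Leblé, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.
6. D. Burghelea, L. Friedlander, T. Kappeler, Meyer–Vietoris type formula for determinants of elliptic differential operators, J. Funct. Anal. 107 (1992), 34–65.
7. T. Can, Y. H. Chiu, M. Laskin, P. Wiegmann, Emergent conformal symmetry and geometric transport properties of quantum Hall states on singular surfaces, Phys. Rev. Lett. 117 (2016).
8. T. Can, M. Laskin, P. Wiegmann, Fractional quantum Hall effect in a curved space: gravitational anomaly and electromagnetic response, Phys. Rev. Lett. 113 (2014).
9. T. Can, P. Wiegmann, Quantum Hall states and conformal field theory on a singular surface, arXiv:1709.04397.
10. D. Chafaï, An optimal Poincaré inequality for the complex Ginibre log-gas, arXiv:2608.19358.
11. L. Hörmander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, Acta Math. 113 (1965), 89–152.
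12. B. Helffer, J. Sjöstrand, On the correlation for Kac-like models in the convex case, J. Stat. Phys. 74 (1994).
13. B. Jancovici, G. Manificat, C. Pisani, Coulomb systems seen as critical systems: finite-size effects in two dimensions, J. Stat. Phys. 76 (1994).
14. V. Kalvin, Determinant of Friederichs Dirichlet Laplacians on 2-dimensional hyperbolic cones, arXiv preprint (2020).
15. V. Kalvin, Polyakov–Alvarez type comparison formulas for determinants of Laplacians on Riemann surfaces with conical singularities, J. Funct. Anal. 280 (2021), arXiv:1910.00104.
16. S. Klevtsov, Lowest Landau level on a cone and zeta determinants, J. Phys. A 50 (2017), arXiv:1609.08587.
17. S. Klevtsov, X. Ma, G. Marinescu, P. Wiegmann, Quantum Hall effect and Quillen metric, Commun. Math. Phys. 349 (2017).
18. X. Ma, G. Marinescu, Holomorphic Morse Inequalities and Bergman Kernels, Birkhäuser, 2007; see also [11].
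19. K. Suzuki, Spectral gap for unlabelled Ginibre interacting Brownian motion, arXiv:2608.17437.
20. S. Serfaty, Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature, Ann. Inst. H. Poincaré Probab. Statist. 59 (2023).
21. S. Shen, J. Yu, Geometric Zabrodin–Wiegmann conjecture for integer quantum Hall states, Commun. Math. Phys. (2025).
22. L. P. Teo, Ruelle zeta function for cofinite hyperbolic Riemann surfaces with ramification points, Lett. Math. Phys. 110 (2020), 61–82.
23. E. Thoma, Overcrowding and separation estimates for the Coulomb gas, Comm. Pure Appl. Math. 77 (2024).
24. C. Webb, M. D. Wong, On the moments of the characteristic polynomial of a Ginibre random matrix, Proc. London Math. Soc. 118 (2019).
25. A. Zabrodin, P. Wiegmann, Large-$N$ expansion for the 2D Dyson gas, J. Phys. A 39 (2006).
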